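\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\ca}{\mathcal}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

\title{Nielsen equivalence in finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
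Let $G$ be a finite group and let $d(G)$ be its minimal number of generators. We prove that all the generating $k$-tuples of $G$ are Nielsen equivalent whenever $k>d(G)$ and $k\geq(\log\log|G|)^c$, where $c$ is an absolute constant. This establishes, in that range, Pak's conjecture on the product replacement graph and Wiegold's conjecture on simple groups. The general bounds available so far were of order $\log|G|$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and let $d(G)$ be its minimal number of generators. Two generating $k$-tuples of $G$ are \emph{Nielsen equivalent} if one is obtained from the other by repeatedly permuting the entries, inverting an entry, and multiplying an entry by another one. The equivalence classes are the orbits of $\Aut(F_k)$, where $F_k$ is the free group of rank $k$. Given a minimal normal subgroup $N$, one may ask whether $G$ has a single class as soon as $G/N$ does. For abelian $N$ this follows from an argument of Dunwoody \cite{Dun}.

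\begin{prop}\label{abelian}
Let $N$ be an abelian minimal normal subgroup of $G$ and let $k>d(G)$. If all the generating $k$-tuples of $G/N$ are Nielsen equivalent, then so are those of $G$.
\end{prop}
\begin{proof}
Let $G=\gen{g_1,\dots,g_{k-1}}$. Every generating tuple is equivalent to some $x\in g_1N\times\dots\times g_{k-1}N\times N$. We may assume $x_k\neq1$, since otherwise the first $k-1$ entries generate $G$ and $x_k$ can be changed at will. These entries generate a supplement of $N$, and $N$ is abelian, so we can replace $x_k$ by any of its $G$-conjugates and then multiply any $x_i$ by it. The conjugates generate $N$. Hence we can turn $x_i$ into $g_i$ for each $i<k$, and finally $x_k$ into $1$.
\end{proof}

So a soluble group has a single class for every $k>d(G)$. When $N$ is non-abelian the argument fails, because the action of $\gen{x_1,\dots,x_{k-1}}$ on $N$ changes at each step. Nevertheless, Pak \cite[Conjecture 2.5.5]{Pak} conjectured that the conclusion holds for all finite groups; equivalently, that the product replacement graph is connected for $k>d(G)$. The case of simple groups, where the condition reads $k\geq3$, is Wiegold's conjecture (see \cite{LubS}). Our main result proves both conjectures once $k$ exceeds a very slowly growing function of the order. All logarithms are to base $2$, and $\nu(G)$ is the product of the orders of the non-abelian composition factors of $G$.

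\begin{thm}\label{main}
There is an absolute constant $c$ with the following property. If $G$ is a finite non-soluble group, $k>d(G)$ and $k\geq(\log\log\nu(G))^c$, then all the generating $k$-tuples of $G$ are Nielsen equivalent.
\end{thm}

Table \ref{tab} indicates where each type of minimal normal subgroup is treated.

\begin{table}[h]
\caption{\label{tab}The proof of Theorem \ref{main} for a minimal normal subgroup $S^m$. The last three rows are combined in Theorem \ref{simple}.}
\begin{tabular}{cc}
\toprule
$S$ & Reference\\
\midrule
abelian & Proposition \ref{abelian}\\
alternating, or of bounded order & Lemma \ref{trans}\\
Lie type, bounded rank & Lemma \ref{structure}, Step 1\\
classical, large rank & Lemma \ref{structure}, Steps 2 and 3\\
\bottomrule
\end{tabular}
\end{table}

\begin{cor}
Wiegold's conjecture holds for every finite non-abelian simple group $S$ and every $k\geq(\log\log|S|)^c$. In particular, it holds for $\mathrm{PSL}_n(2)$ when $k\geq(2\log n)^c$.
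\end{cor}

We now compare this with earlier work. For arbitrary groups, a single class was known for $k\geq2\log|G|$ \cite{Gil}, and more precisely for $k\geq d(G)+m(G)$, where $m(G)$ is the largest size of an irredundant generating set \cite[Section 2.2]{Pak}. There are good bounds for $m(G)$ \cite{Har}, but $m(\mathrm{PSL}_n(2))\geq n$, so they cannot give less than a linear bound in the rank. Wiegold's conjecture is known for some groups of rank one \cite{Gil,Ev}. Avni and Garion \cite{AG} proved it for groups of Lie type of rank $r$ when $k$ exceeds an unspecified function of $r$. Their bound does not depend on the field, and in that respect Theorem \ref{main} does not supersede it. We do not settle either conjecture for bounded $k$, and we make no attempt to optimize $c$.

Our starting point is the work of Costantini, Lucchini and Nemmi \cite{CLN} on abelian supplements in almost simple groups. Their theorem was designed to lift the connectivity of the rank graph through a non-abelian chief factor, a task completed in \cite{LN}. We address the same lifting problem when only Nielsen moves are allowed. An entry can then no longer be exchanged for a conveniently chosen element, and the role of \cite{CLN} is taken by the following result, which does not depend on the classification of finite simple groups.

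\begin{thm}\label{linintro}
There is an absolute constant $c$ with the following property. Let $G$ be a finite irreducible linear group of degree $n\geq4$ over an algebraically closed field. Then every generating tuple of $G$ is Nielsen equivalent to one in which at most $(\log n)^c$ of the entries already generate an irreducible subgroup.
\end{thm}

Extraspecial $2$-groups show that $2\log n$ entries may be needed.

The paper is organized as follows. In Section \ref{sec_pre} we introduce random tuples in a Nielsen class. In Section \ref{sec_thr} we show that their monotone properties have sharp thresholds, using property (T) for $\Aut(F_k)$. In Section \ref{sec_forms} this is applied to multilinear forms, and in Section \ref{sec_lin} we deduce Theorem \ref{linintro}. Section \ref{sec_simple} deals with simple groups, and Section \ref{sec_main} contains the proof of Theorem \ref{main}.

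\section{Notation and preliminary results}\label{sec_pre}

Throughout, $\F$ is an algebraically closed field and $L$ is an integer larger than a suitable absolute constant. Inequalities that hold for all large $L$ are used without comment.

Let $Y\leq G$. A \emph{$Y$-move} on $G^k$ permutes the entries, inverts an entry, or multiplies an entry on the right by another entry or by a fixed element of $Y$. The orbits of the group generated by these moves are the \emph{$Y$-classes}, so the $1$-classes are the Nielsen classes. Within a $Y$-class, $x_i$ can be multiplied on either side by any element of $\gen{Y,x_l\mid l\neq i}$.

\begin{defn}
A \emph{random system} $(G,Y,x)$ of length $k$ consists of a finite group $G$, a subgroup $Y$, and a tuple $x$ uniformly distributed on a $Y$-class in $G^k$, with $G=\gen{Y,x}$. We write $A_j=\gen{Y,x_1,\dots,x_j}$ and $\gen{x_I}=\gen{x_i\mid i\in I}$.
\end{defn}

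The distribution of $x$ is invariant under $Y$-moves. In particular the entries are exchangeable, and we may condition as follows.
\begin{itemize}
\item[(C1)] Given the $Y$-class of $(x_1,\dots,x_h)$, the triple $(A_h,Y,(x_1,\dots,x_h))$ is a random system.
\item[(C2)] Given $x_1,\dots,x_j$ and the $A_j$-class of $(x_{j+1},\dots,x_k)$, the triple $(G,A_j,\allowbreak(x_{j+1},\dots,x_k))$ is a random system.
\item[(C3)] Given the $1$-class of $x$, the triple $(\gen x,1,x)$ is a random system.
\end{itemize}

The next two lemmas are versions of the random subproduct method of \cite{BCFLS}.

\begin{lemma}\label{escape}
Let $(G,Y,x)$ be a random system and let $M<G$. Given all the entries other than $x_i$, we have $x_i\in M$ with probability at most $1/2$. Consequently, if $M<G$ is determined by $x_1,\dots,x_j$, then $x_{j+1},\dots,x_{j+u}$ all lie in $M$ with conditional probability at most $2^{-u}$.
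\end{lemma}
\begin{proof}
Let $K=\gen{Y,x_l\mid l\neq i}$. If $K\leq M$, then $x_i\notin M$. Otherwise, $x_i$ is uniformly distributed on a union of cosets $gK$, and $|gK\cap M|\leq|K\cap M|\leq|K|/2$.
\end{proof}

\begin{lemma}\label{trans}
Let $(G,Y,x)$ be a random system and let $G$ act transitively on a set of size at most $2^L$. If $L^5\leq j\leq k$, then $A_j$ is intransitive with probability at most $2^{-L^4}$.
\end{lemma}
\begin{proof}
Let $o_i$ be the number of orbits of $A_i$. If $o_i\geq2$, then by Lemma \ref{escape} each orbit is moved by $x_{i+1}$ with probability at least $1/2$. An orbit that is moved merges with another one. Hence $\E(o_{i+1}-1)\leq\frac34\E(o_i-1)$, and $\E(o_j-1)\leq2^L(3/4)^j$.
\end{proof}

\section{A threshold for Nielsen classes}\label{sec_thr}

Let $\SAut(F_k)$ be the subgroup of index $2$ in $\Aut(F_k)$ generated by the transvections $x_i\mapsto x_ix_l^{\pm1}$ and $x_i\mapsto x_l^{\pm1}x_i$. We need the bound on its Kazhdan constant obtained by Kaluba, Kielak and Nowak \cite{KKN}.

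\begin{thm}\label{KKN}
There is an absolute constant $\kappa>0$ such that the following holds for all $k\geq6$. If $v$ is a vector in a unitary representation of $\SAut(F_k)$ without non-zero invariant vectors, then $\|\tau v-v\|\geq\kappa\|v\|/\sqrt k$ for some transvection $\tau$.
\end{thm}

The link between property (T) and product replacement is due to Lubotzky and Pak \cite{LP}. We use it to prove an analogue of Rossman's threshold theorem for subspaces of a finite vector space \cite{Ros}.

\begin{prop}\label{threshold}
There is an absolute constant $c_1$ with the following property. Let $(G,1,x)$ be a random system of length $k\geq c_1j^2$, where $j\geq1$. Let $\ca U$ be a family of subgroups of $G$ closed under taking overgroups, and let $\mu_i$ be the probability that $A_i\in\ca U$. Then
\[
\mu_{j+1}\geq\mu_j+\tfrac1{56}\,\mu_j(1-\mu_j).
\]
In particular, the odds $\mu_j/(1-\mu_j)$ are multiplied by at least $57/56$ in passing from $j$ to $j+1$.
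\end{prop}

\begin{proof}
For a $j$-set $I$ of indices, let $f_I$ be the indicator of the event $\gen{x_I}\in\ca U$. Put $f=f_{\{1,\dots,j\}}$, $\sigma=\mu_j(1-\mu_j)$ and $\eta=\mu_{j+1}-\mu_j$. Norms are $L^2$-norms.
\setcounter{step}{0}
\begin{step}
If $I$ and $J$ are disjoint, then $\|f_I-f_J\|^2\geq\sigma$.
\end{step}
By exchangeability, the covariance $\gamma$ of $f_I$ and $f_J$ is the same for all disjoint pairs. Take disjoint $j$-sets $I_1,\dots,I_b$, with $b=\lfloor k/j\rfloor$, and let $v=\sum_a(f_{I_a}-\mu_j)$. The Nielsen class is either one $\SAut(F_k)$-orbit or two orbits exchanged by inverting $x_k$. This inversion fixes $v$, so $v$ is orthogonal to the invariant functions. A transvection changes at most one summand of $v$, and so $\|\tau v-v\|^2\leq4\sigma$. Theorem \ref{KKN} gives
\[
b(b-1)\gamma\leq\|v\|^2\leq4\sigma k/\kappa^2.
\]
As $b(b-1)\geq k^2/4j^2\geq c_1k/4$, we get $\gamma\leq\sigma/2$ when $c_1$ is large. Thus $\|f_I-f_J\|^2=2\sigma-2\gamma\geq\sigma$.

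\medskip
For $w\in G^j$, let $f^w$ be the indicator of $\gen{x_1w_1,\dots,x_jw_j}\in\ca U$. For $g\in G$ and $e\in\{0,1\}^j$, write $g^e=(g^{e_1},\dots,g^{e_j})$. Let $H=\gen{x_{j+2},\dots,x_k}$. Given $x$, choose $u\in H$ and $e\in\{0,1\}^j$ uniformly and independently.
\begin{step}
We have $\|f-f^{u^e}\|^2\leq8\eta$.
\end{step}
Let $y=x_{j+1}$. Both $f$ and $f^{y^e}$ have mean $\mu_j$ and are bounded above by the indicator of $A_{j+1}\in\ca U$. Therefore $\|f-f^{y^e}\|^2\leq2\eta$. For each fixed $e$, the distribution of $x$ is unchanged if we replace $y$ by $uy$, and also if we replace $x_i$ by $x_iu^{e_i}$ for all $i\leq j$. Hence
\[
\|f-f^{(uy)^e}\|^2\leq2\eta\qquad\text{and}\qquad\|f^{u^e}-f^{(uy)^e}\|^2\leq2\eta,
\]
and the claim follows from the triangle inequality.

\begin{step}
We complete the proof.
\end{step}
Condition on $x_{j+1},\dots,x_k$ and on the cosets $x_1H,\dots,x_jH$. Then $f$ becomes a function on $H^j$ with the uniform measure; let $f_0$ be its mean. Consider a non-trivial irreducible unitary representation of $H^j$, and let $\rho_i$ be its restriction to the $i$-th factor. Some $\rho_i$, say $\rho_1$, has no non-zero invariant vectors. The average of $u^e$ acts as $\E_u\prod_i\frac12(1+\rho_i(u))$, a mean of products of commuting contractions. For every vector $v$ we have $\E_u\|\frac12(1+\rho_1(u))v\|^2=\frac12\|v\|^2$, so this average has norm at most $1/\sqrt2$. Removing the conditioning, we find
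\[
(2-\sqrt2)\|f-f_0\|^2\leq\|f-f^{u^e}\|^2\leq8\eta,
\]
whence $\|f-f_0\|^2\leq14\eta$.

Now let $z=(x_{j+2},\dots,x_{2j+1})\in H^j$. Then $\|f^z-f_0\|=\|f-f_0\|$, so $\|f-f^z\|^2\leq56\eta$. Replacing each $z_i$ by $x_iz_i$ is a sequence of moves. Thus $(f,f^z)$ is distributed as $(f_I,f_J)$ for disjoint $I$ and $J$, and Step 1 gives $\sigma\leq56\eta$.
\end{proof}

\section{Multilinear forms}\label{sec_forms}

Let $E$ be a finite-dimensional $\F$-space. A multilinear form $\theta\colon E^r\to\F$ has \emph{width at most $D$} if, for every $0<i<r$, we can write $\theta(u,v)=\alpha(u)\cdot\beta(v)$ with multilinear maps $\alpha\colon E^i\to\F^D$ and $\beta\colon E^{r-i}\to\F^D$, where the dot is the standard bilinear form. Fixing an initial or final segment of the arguments preserves this property.

Suppose that a subspace $E_g\subseteq E$ is given for each $g\in G$, in such a way that
\begin{equation}\label{subadd}
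E_{gh}\subseteq E_g+E_h\qquad\text{for all }g,h\in G.
\end{equation}
For $H\leq G$, put $E_H=\sum_{g\in H}E_g$. We say that $H$ \emph{supports} $\theta$ if $\theta$ does not vanish on $(E_H)^r$.

\begin{prop}\label{forms}
Let $(G,Y,x)$ be a random system of length $k\geq L^{14}$. Let $\theta$ be a form with $1\leq r\leq2^L$ arguments and width at most $2^L$, supported by $G$. Then $\gen{x_1,\dots,x_{2L^6}}$ fails to support $\theta$ with probability at most $2^{-L^4/2}$.
\end{prop}

The proof cuts the list of arguments in half, as in identity testing for algebraic branching programs \cite{FS}. Its second step adapts the linear algebra proof of Bollob\'as's inequality on set pairs \cite{Bol}.

\begin{proof}
Put $D=2^L$ and, for $0\leq s\leq L$,
\[
t_s=L^6+sL^5,\qquad k_s=L^{13}+2sL^6,\qquad\delta_s=(2^{s+1}-1)2^{-L^4}.
\]
We prove by induction on $s$, for all random systems at once, that if $r\leq2^s$ and $k\geq k_s$, then $\gen{x_1,\dots,x_{t_s}}$ fails to support $\theta$ with probability at most $\delta_s$. The case $s=L$ implies the statement.

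If $s=0$, then $\theta$ is linear. By \eqref{subadd}, the set of $g$ with $\theta(E_g)=0$ is empty or a proper subgroup of $G$, and Lemma \ref{escape} applies.

Now let $2^s<r\leq2^{s+1}$, $k\geq k_{s+1}$ and $t=t_s$. Write $r=r_1+r_2$ with $1\leq r_1,r_2\leq2^s$. Call a pair $(I,J)$ of $t$-sets of indices \emph{linked} if $\theta$ does not vanish on $(E_{\gen{x_I}})^{r_1}\times(E_{\gen{x_J}})^{r_2}$. The probability of this event depends only on $d=|I\setminus J|$, and we denote it by $p_d$.

\setcounter{step}{0}
\begin{step}
We have $p_t\geq1-2\delta_s$.
\end{step}
Choose $u\in(E_G)^{r_1}$ such that $G$ supports $\theta(u,\cdot)$. With probability at least $1-\delta_s$, so does $\gen{x_1,\dots,x_t}$. In that case choose $v\in(E_{\gen{x_1,\dots,x_t}})^{r_2}$, depending only on $x_1,\dots,x_t$, with $\theta(u,v)\neq0$. Then $G$ supports $\theta(\cdot,v)$. Since $k-t\geq k_s$, (C2) and the inductive hypothesis show that $\gen{x_{t+1},\dots,x_{2t}}$ supports $\theta(\cdot,v)$ with conditional probability at least $1-\delta_s$.

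\medskip
In particular, $\gen x$ supports $\theta$ with probability at least $1-2\delta_s$. As $\delta_{s+1}=2\delta_s+2^{-L^4}$, it suffices by (C3) to bound the probability of failure by $2^{-L^4}$ when $Y=1$. We assume $Y=1$ from now on. Step 1 applies to this system as well, and gives $p_t\geq1/2$.

\begin{step}
If $p_d\geq27\cdot D\,e^{-d/16}$, then $9D/p_{d'}\leq(9D/p_d)^2$ for some $d'\leq3d/4$.
\end{step}
Let $Q=\lceil2D/p_d\rceil\leq3D/p_d\leq e^{d/16}$. Two random subsets of $\{1,\dots,d\}$ differ in fewer than $d/4$ places with probability at most $e^{-d/8}$, by Hoeffding's inequality. So there are subsets $P_1,\dots,P_Q$ with $|P_a\mathbin\triangle P_b|\geq d/4$ for $a\neq b$. Take a set $C$ of $t-d$ indices and $2d$ further indices $u_1,v_1,\dots,u_d,v_d$, and define
\begin{align*}
I_a&=C\cup\{u_i\mid i\in P_a\}\cup\{v_i\mid i\notin P_a\},\\
J_a&=C\cup\{v_i\mid i\in P_a\}\cup\{u_i\mid i\notin P_a\}.
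\end{align*}
Then $|I_a\setminus J_b|=d-|P_a\mathbin\triangle P_b|$, which equals $d$ if $a=b$ and is at most $3d/4$ otherwise.

Let $X$ be the number of linked pairs $(I_a,J_a)$, and let $X'$ be the number of linked pairs $(I_a,J_b)$ with $a\neq b$. After discarding at most $X'$ of the values $a$ counted by $X$, no two distinct remaining values give a linked pair. For each remaining $a$, choose arguments witnessing that $(I_a,J_a)$ is linked, and let $\alpha_a,\beta_a\in\F^D$ be their images under $\alpha$ and $\beta$. The matrix $(\alpha_a\cdot\beta_b)$ is diagonal and invertible, so $X\leq D+X'$. Taking expectations, $Qp_d\leq D+Q^2p_{d'}$ for some $d'\leq3d/4$. Hence $p_{d'}\geq D/Q^2\geq p_d^2/9D$.

\begin{step}
We complete the induction.
\end{step}
Start from $d=t\leq2L^6$, where $\log(9D/p_d)\leq2L$, and apply Step 2 as long as $d>L^5/2$. At most $1+\log_{4/3}(4L)$ applications are made, and each at most doubles $\log(9D/p_d)$. This quantity therefore stays below $4L(4L)^{2.41}\leq L^4$, so the hypothesis of Step 2 is satisfied each time. We end with $d\leq L^5/2$ and $p_d\geq2^{-L^4}$.

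If $(I,J)$ is linked, then $\gen{x_{I\cup J}}$ supports $\theta$. Thus, for the family $\ca U$ of subgroups supporting $\theta$, we have $\mu_{t+d}\geq2^{-L^4}$. Since $k\geq L^{13}\geq c_1(2L^6)^2$, Proposition \ref{threshold} applies to every $j\leq t_{s+1}$. There are at least $L^5/2$ steps from $t+d$ to $t_{s+1}$, and so $1-\mu_{t_{s+1}}\leq2^{-L^4}$.
\end{proof}

\section{Linear groups}\label{sec_lin}

In this section we prove Theorem \ref{linintro}. We begin with the case in which a large composition factor is already present. The first lemma is the submodularity argument familiar from Harder--Narasimhan filtrations.

\begin{lemma}\label{HN}
Let $K$ be a finite group and let $X$ be an $\F K$-module of dimension at most $n$, all of whose proper submodules have dimension less than $n/3$. Let $U\subseteq X$ be a subspace with $\dim U>2n/3$, and let $\psi$ be a linear map on $X$ of rank $\rho$. Then the average of $\dim\psi(wU)$ over $w\in K$ is at least $\rho/3$.
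\end{lemma}
\begin{proof}
For subspaces $Z$ of $X$, let $h(Z)=\E_w\dim\psi(wZ)-\frac\rho n\dim Z$. This function is $K$-invariant, takes finitely many values, and satisfies $h(Z+Z')+h(Z\cap Z')\leq h(Z)+h(Z')$. Its minimizers are therefore closed under sums, and the largest one, $Z_0$, is a submodule. If $Z_0=X$, then $h(Z_0)\geq0$; otherwise $h(Z_0)\geq-\rho/3$. So $h(U)\geq-\rho/3$, which gives the claim.
\end{proof}

\begin{lemma}\label{large}
Let $(G,Y,x)$ be a random system of length $k>2L^5$, and let $V$ be an irreducible $\F G$-module of dimension $n\leq2^L$. If $Y$ has a composition factor of dimension greater than $2n/3$ on $V$, then $A_{L^5}$ is reducible with probability at most $2^{-L^4}$.
\end{lemma}
\begin{proof}
Every $H\geq Y$ has exactly one composition factor of dimension greater than $2n/3$. Let $\Sigma(H)$ be the smallest $H$-submodule involving it. The proper submodules of $\Sigma(H)$ have dimension less than $n/3$, and $\Sigma(H)\subseteq\Sigma(H')$ when $H\leq H'$. Put $\sigma_j=\E\dim\Sigma(A_j)$.

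Fix $j<k$ and let $K=\gen{Y,x_l\mid l\neq j+1}$. Condition on the entries other than $x_{j+1}$ and on the coset $x_{j+1}K=gK$, so that $x_{j+1}=gw$ with $w$ uniform in $K$. Apply Lemma \ref{HN} with $X=\Sigma(K)$, $U=\Sigma(A_j)$ and $\psi(v)=gv+U\in V/U$. The rank of $\psi$ is at least $\dim X-\dim U$, and $\Sigma(A_{j+1})\supseteq U+gwU$. Since $K$ is distributed as $A_{k-1}$, we obtain
\[
\sigma_{j+1}-\sigma_j\geq\tfrac13(\sigma_{k-1}-\sigma_j).
\]
Hence, for $j=L^5$, we have $\Sigma(A_j)\neq\Sigma(A_{k-1})$ with probability at most $n(2/3)^{L^5}$. If equality holds, then $x_{j+1},\dots,x_{k-1}$ stabilize $\Sigma(A_j)$. By Lemma \ref{escape}, the probability that this happens with $\Sigma(A_j)\neq V$ is at most $2^{-L^5}$.

The same applies to the dual module. So, outside an event of probability $2^{-L^4}$, all proper $A_j$-submodules of $V$ and of $V^*$ have dimension less than $n/3$. Then $A_j$ is irreducible.
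\end{proof}

\begin{thm}\label{linear}
Let $(G,Y,x)$ be a random system of length $k\geq L^{16}$, and let $V$ be an irreducible $\F G$-module of dimension $n\leq2^L$. Then $A_{L^{16}}$ is reducible with probability at most $2^{-L^3}$.
\end{thm}

\begin{proof}
Let $T_i=2iL^{14}$, $\epsilon_0=0$ and $\epsilon_i=2^L\epsilon_{i-1}+2^{1-L^4/2}$. We show by induction on $i\leq2L$ that, if $n\leq\min\{2^L,(3/2)^i\}$ and $k\geq T_i$, then $A_{T_i}$ is reducible with probability at most $\epsilon_i$. The case $i=2L$ implies the theorem, and the case $i=0$ is trivial.

Let $i\geq1$ and put
\[
a=T_{i-1}+L^5,\qquad b=a+2L^6,\qquad h=a+L^{14},\qquad K=A_h.
\]
For $H\leq G$, write $\ca A(H)$ for the span of the image of $H$ in $\End(V)$, and let $J$ be the radical of $\ca A(K)$. Let $r\geq0$ be maximal with $J^r\neq0$; note that $r<n$. Let $\ca S$ be the event that all the composition factors of $K$ on $V$ have dimension at most $2n/3$. In the first two steps we use (C1) to condition on a $Y$-class of $(x_1,\dots,x_h)$ for which $\ca S$ holds.

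\setcounter{step}{0}
\begin{step}
We have $\ca A(A_a)+J=\ca A(K)$, except with probability $n\epsilon_{i-1}+n^22^{-L^5}$.
\end{step}
By induction, $A_{T_{i-1}}$ is irreducible on every composition factor of $K$, except with probability $n\epsilon_{i-1}$. Suppose that two non-isomorphic factors become isomorphic on restriction to $A_{T_{i-1}}$. The isomorphism is unique up to a scalar, and the elements of $K$ commuting with it form a proper subgroup.By Lemma \ref{escape}, it survives for $A_a$ with probability at most $2^{-L^5}$. If no such isomorphism survives, the density theorem shows that $\ca A(A_a)$ maps onto $\ca A(K)/J$.

\begin{step}
If $\ca A(A_a)+J=\ca A(K)$, then $(\ca A(A_b)\cap J)^r\neq0$, except with conditional probability $2^{-L^4/2}$.
\end{step}
We may assume $r\geq1$. Condition on $x_1,\dots,x_a$. Let $E=J/J^2$ and let $\ca C$ be the image of $\ca A(A_a)$ in $\ca A(K)/J^2=\ca C+E$. For $g\in K$, the image of $\ca A(\gen{A_a,g})$ is $\ca C+E_g$, where $E_g$ is its intersection with $E$. Each $E_g$ is a $\ca C$-bimodule containing $\ca C\cap E$, and products of two elements of $E$ vanish. So $\ca C+E_g+E_{g'}$ is a subalgebra meeting $E$ in $E_g+E_{g'}$. This proves \eqref{subadd}, and in the same way $E_K=E$.

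Choose $v\in V$ and $\phi\in V^*$ with $\phi(J^rv)\neq0$. Since $J^{r+1}=0$, the formula
\[
\theta(m_1+J^2,\dots,m_r+J^2)=\phi(m_1\cdots m_rv)
\]
defines a multilinear form on $E$. It has width at most $n$ and is supported by $K$. By (C2) and Proposition \ref{forms}, it is supported by $\gen{x_{a+1},\dots,x_b}$, except with probability $2^{-L^4/2}$. For $g\in A_b$, the elements of $E_g$ have representatives in $\ca A(A_b)\cap J$, and the claim follows.

\begin{step}
The event $\ca S$ has probability at most $n\epsilon_{i-1}+(n^2+1)2^{-L^5}+2^{-L^4/2}$.
\end{step}
Let $J_b$ be the radical of $\ca A(A_b)$ and let $r'\geq0$ be maximal with $J_b^{r'}\neq0$. Choose a simple $A_b$-submodule $U$ of $J_b^{r'}V$. The point is that $U$ can be chosen as a function of $x_1,\dots,x_b$ alone.

Suppose that $\ca S$ and the conclusions of Steps 1 and 2 hold. Then $J_b=\ca A(A_b)\cap J$ and $r'=r$, so $JU\subseteq J^{r+1}V=0$. As $\ca A(K)=\ca A(A_b)+J$, the subspace $U$ is a simple $K$-submodule, and $U\neq V$ by $\ca S$. Thus $x_{b+1},\dots,x_h$ all lie in the stabilizer of $U$, which is a proper subgroup of $G$. By Lemma \ref{escape}, applied to the original system, this has probability at most $2^{-(h-b)}\leq2^{-L^5}$.

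\medskip
Finally, if $\ca S$ fails, we apply (C2) and Lemma \ref{large} with $K$ in place of $Y$, as we may since $T_i-h>2L^5$. Then $A_{T_i}$ is reducible with conditional probability at most $2^{-L^4}$. The sum of the error terms is at most $\epsilon_i$.
\end{proof}

Theorem \ref{linintro} follows by taking $Y=1$ and $L$ minimal subject to our assumptions.

\section{Simple groups}\label{sec_simple}

To handle the minimal normal subgroups of an arbitrary group, we need to work with quotients of subgroups of small index. Throughout this section, $(G,Y,x)$ is a random system of length $k$, $G_1$ is a subgroup of $G$ of index $m$, and $\pi\colon G_1\to S$ is an epimorphism. We put $R_j=\pi(A_j\cap G_1)$, and we call $A_j$ \emph{transitive} if $A_jG_1=G$. In the first two lemmas $S$ need not be simple.

\begin{lemma}\label{tw_escape}
Condition on $x_1,\dots,x_j$. If $A_j$ is transitive and $R_j\leq M<S$, then $R_{j+u}\leq M$ with probability at most $2^{-u}$.
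\end{lemma}
\begin{proof}
A transversal of $G_1$ contained in $A_j$ defines a homomorphism $G\to S\wr\Sym(m)$. Let $\hat M$ be the preimage of $M\wr\Sym(m)$. For $H\geq A_j$, we have $\pi(H\cap G_1)\leq M$ if and only if $H\leq\hat M$. So $\hat M\neq G$, and Lemma \ref{escape} applies.
\end{proof}

\begin{lemma}\label{tw_irr}
Let $W$ be an irreducible $\F S$-module with $m\dim W\leq2^L$, and let $k\geq L^{16}$. Then $R_{L^{16}}$ is reducible on $W$ with probability at most $2^{-L^3}$.
\end{lemma}
\begin{proof}
Take a prime $r>|G|$ different from the characteristic of $\F$. Let $\Lambda=\F_r^m$ be the permutation module on the cosets of $G_1$, and let $\hat G=\Lambda\rtimes G$. Extend the action of $G$ on $\hat V=\mathrm{Ind}_{G_1}^GW$ to $\hat G$, letting $\Lambda$ act on each of the $m$ summands by scalars, through the corresponding coordinate. These $m$ characters are distinct, so $\hat G$ is irreducible.

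A tuple in the class of $x$ has a lift $\hat x$ with $\gen{Y,\hat x}=\hat G$. Indeed, a maximal supplement of $\Lambda$ meets it in a maximal submodule, with quotient $U$ say, and contains a random lift with probability $|U|^{-k}$. There are at most $m$ isomorphism types for $U$. Each arises from at most $|\Hom_G(\Lambda,U)|\leq|U|$ submodules, and each submodule from at most $|U|$ supplements, by the Schur--Zassenhaus theorem. The probability of failure is thus at most $mr^{2-k}<1$.

The $Y$-class of $\hat x$ projects onto that of $x$ with fibres of equal size, and we apply Theorem \ref{linear} to it. If $\gen{Y,\hat x_1,\dots,\hat x_j}$ is irreducible on $\hat V$, then the stabilizer of the summand $W$ is irreducible on $W$. Up to scalars, it acts as $R_j$.
\end{proof}

From now on we use the classification of finite simple groups. We need the following facts, in which $S$ is non-abelian simple and the implied constants are absolute.
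\begin{itemize}
\item[(F1)] $|\Out(S)|=O(\log|S|)$. If $S$ is of Lie type and of bounded rank, then $\log|S|=O(\log|S:M|)$ for all $M<S$ \cite[Sections 5.1--5.3]{KL}.
\item[(F2)] Let $S$ be classical and let $M$ be a maximal subgroup irreducible on the natural module. Then $\log|S|=O(\log|S:M|)$, unless $S$ is symplectic in characteristic $2$ and $M$ is an orthogonal group. This follows from the bound on base sizes in \cite{LS}.
\item[(F3)] A $6$-transitive subgroup of $\Alt(n)$ is equal to $\Alt(n)$ \cite{Cam}.
\end{itemize}

Testing subgroups on the adjoint module, or on $V\otimes V^*$, is an idea found in \cite{AG} and \cite{GT}. We prove the version that we need.

\begin{lemma}\label{structure}
There is an absolute integer $c_2\geq2$ with the following property. Let $S$ be a simple group of Lie type in characteristic $p$, with $|S|>c_2$, and put $\ell=\log|S|$. Then there is a set $\ca W$ of at most $c_2$ irreducible $\overline\F_pS$-modules, of dimension at most $c_2\ell$, such that the following holds.

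If $R_0\leq S$ is irreducible on every member of $\ca W$, then there is a set $\ca M(R_0)$ of at most $c_2$ proper subgroups of $S$ containing $R_0$, such that every $R$ with $R_0\leq R<S$ that lies in no member of $\ca M(R_0)$ has a normal subgroup $B=S_1\times\dots\times S_a$, where the $S_e$ are non-abelian simple and
\begin{equation}\label{shape}
0\leq a\leq c_2,\qquad\log|S_e|\leq(1-1/c_2)\ell,\qquad\log|R:B|\leq c_2(\log\ell)^2.
\end{equation}
\end{lemma}

\begin{proof}
We fix a large constant $n_0$, and treat separately the classical groups of dimension at least $n_0$.
\setcounter{step}{0}
\begin{step}
We deal with the groups of bounded rank.
\end{step}
Let $\ca W=\{W\}$, where $W$ is a non-trivial composition factor of the Lie algebra of the ambient algebraic group. Its dimension $D$ is bounded, and we may assume $|S|>D!$, so $S$ is primitive on $W$. Let $\ca M(R_0)$ consist of the stabilizers in $S$ of the systems of imprimitivity of $R_0$.

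There are boundedly many such systems. Indeed, a finite completely reducible linear group of degree $D$ is generated by $3D/2$ elements \cite{KR}, so $R_0$ has boundedly many subgroups $R_1$ of index at most $D$. A block $W_1$ with stabilizer $R_1$ is a simple $R_1$-submodule of $W$, and $\Hom_{R_1}(W_1,W)\cong\End_{R_0}(W)$ has dimension $1$. So $W_1$ is determined by its isomorphism type.

If $R\geq R_0$ lies in no member of $\ca M(R_0)$, it is primitive. Its abelian normal subgroups are then scalar, hence trivial. So its socle is a product $B=S_1\times\dots\times S_a$ of non-abelian simple groups, and $R\leq\Aut(B)$. As $B$ acts faithfully and homogeneously, $2^a\leq D$. Now (F1) gives \eqref{shape}.

\begin{step}
For classical groups of dimension $n\geq n_0$, we restrict the possible submodules.
\end{step}
We regard odd-dimensional orthogonal groups in characteristic $2$ as symplectic groups. Let $V$ be the natural module, extended to $\overline\F_p$, and let $\ca W$ be the set of composition factors of $S$ on $\End(V)$. By \cite[Table 2]{Lue} and Steinberg's theorem \cite{St}, at most four composition factors are trivial, and the others are as follows.
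\begin{itemize}
\item For linear and unitary groups, there is one, of dimension at least $n^2-2$.
\item For symplectic and orthogonal groups with $p$ odd, there are two, of dimensions within $2$ of $\binom n2$ and $\binom{n+1}2$.
\item For symplectic and orthogonal groups with $p=2$, there are two of dimension within $2$ of $\binom n2$, and one of dimension $n$.
\end{itemize}
A subgroup $R\geq R_0$ has the same composition factors. Therefore:

\smallskip
$(*)$ \emph{No $R$-submodule of $\End(V)$ has dimension in $[5,n-1]$, in $[n+5,n^2/3]$, or equal to $n^2/2$; and none that contains the identity has dimension $n$.}

\begin{step}
We complete the proof for these groups.
\end{step}
Let $\hat R$ be the preimage of $R$ in the quasisimple classical group on $V$. An invariant subspace $U$ of dimension $0<u<n$ would give the submodule $\Hom(V/U,U)$, of dimension $u(n-u)$, contrary to $(*)$. So $\hat R$ is irreducible. If it permuted $j\geq2$ blocks $V_i$, the span of the projections would force $j\leq4$, and then $\bigoplus\End(V_i)$, of dimension $n^2/j$, would contradict $(*)$. So $\hat R$ is primitive.

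A non-scalar normal subgroup of $\hat R$ therefore spans a matrix algebra of degree $u\geq2$, whose centralizer is a matrix algebra of degree $v=n/u$. Both are submodules containing the identity. By $(*)$, $\min\{u,v\}\leq2$, and equality is excluded by the dimension $n^2/4$. Thus $v=1$: every non-scalar normal subgroup of $\hat R$ is irreducible.

Let $B$ be a minimal normal subgroup of $R$, with preimage $P\leq\hat R$. Suppose that $B$ is abelian. Representatives in $P$ of distinct elements of $B$ afford distinct linear characters of $P$ under conjugation, so they are linearly independent and $|B|\leq n^2$. Commutation embeds $C_R(B)$ in $\Hom(B,\overline\F_p^\times)$. Hence $|R|\leq|B|\,|\Aut(B)|$ and $\log|R|=O((\log n)^2)$. As $n^2=O(\ell)$, \eqref{shape} holds for the trivial normal subgroup.

Suppose that $B=S_1\times\dots\times S_a$ is non-abelian. Then $V=V_1\otimes\dots\otimes V_a$, and the submodule $\sum\End(V_i)$ has dimension $a(n^{2/a}-1)+1$. This is $2n-1$ for $a=2$, and lies in $[5,n-1]$ for $a\geq3$. So $a=1$. Since the quasisimple group $P'$ is irreducible, $C_R(B)=1$, and (F1) bounds $|R:B|$.

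It remains to bound $|B|$. If $S$ is symplectic and $p=2$, then $R_0$ preserves at most one quadratic form polarizing to the symplectic form, because the difference of two is the square of an invariant linear form. Let $\ca M(R_0)$ consist of the stabilizer of this form if it exists, and let $\ca M(R_0)$ be empty in all other cases. Then (F2) gives \eqref{shape}.
\end{proof}

\begin{thm}\label{simple}
Let $\lambda$ be an integer larger than a suitable absolute constant, and let $L=\lambda^4$. Suppose that $S$ is non-abelian simple, $\log|S|\leq2^\lambda$, $m\leq2^{2\lambda}$ and $k\geq L^{18}$. Then $R_{L^{18}}=S$ with probability at least $3/4$.
\end{thm}

\begin{proof}
Write $c=c_2$, which we may take larger than the orders of the sporadic groups. Put $T_i=iL^{17}$ and $\epsilon_i=(2c)^i2^{-L^2}$. We prove by induction on $i\leq c\lambda$ that, if
\[
\log|S|\leq\min\{2^\lambda,(1-1/c)^{-i}\},\qquad\log m\leq L/2-ic\lambda^2,\qquad k\geq T_i,
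\]
then $R_{T_i}\neq S$ with probability at most $\epsilon_i$. The case $i=c\lambda$ implies the theorem, and the case $i=0$ is vacuous.

If $|S|\leq c$, let $S_0=1$. If $S$ is a larger alternating group, let $S_0$ be the stabilizer of six points. Then $|G:\pi^{-1}(S_0)|\leq2^L$. By Lemma \ref{trans}, we have $R_{T_i}S_0=S$ except with probability $2^{-L^4}$, and this forces $R_{T_i}=S$ by (F3). So we may assume that Lemma \ref{structure} applies to $S$. Let $h=T_{i-1}+3L^{16}\leq T_i$ and $K=A_h$.

\setcounter{step}{0}
\begin{step}
Except with probability $(2c+1)2^{-L^3}$, the group $K$ is transitive, and either $R_h=S$ or $R_h$ has a normal subgroup $B$ satisfying \eqref{shape}.
\end{step}
By Lemmas \ref{trans} and \ref{tw_irr}, except with probability $(c+1)2^{-L^3}$, the group $A_{L^{16}}$ is transitive and $R_{L^{16}}$ is irreducible on all members of $\ca W$. By Lemma \ref{tw_escape}, $R_h$ then lies in a member of $\ca M(R_{L^{16}})$ with probability at most $c2^{-L^3}$. Now apply Lemma \ref{structure}.

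\medskip
Using (C1), condition on a $Y$-class of $(x_1,\dots,x_h)$ for which $K$ is transitive and $R_h$ has such a subgroup $B=S_1\times\dots\times S_a$. Let $j=T_{i-1}+L^{16}$ and $j'=j+L^{16}$.

\begin{step}
Except with conditional probability $c\epsilon_{i-1}+2^{1-L^3}$, the group $A_{j'}$ is transitive and $R_{j'}=R_h$.
\end{step}
The subgroup $K_2=K\cap\pi^{-1}(B)$ satisfies $\log|K:K_2|\leq\log m+c\lambda^2$ and maps onto each $S_e$. By Lemma \ref{trans} and the inductive hypothesis, applied in $K$, we may assume that $A_jK_2=K$ and that $A_j\cap K_2$ maps onto each $S_e$, at a cost of $2^{-L^4}+c\epsilon_{i-1}$. Then $A_j$ is transitive, $R_jB=R_h$, and $R_j\cap B$ is subdirect in $B$.

A subgroup between $R_j$ and $R_h$ is determined by its intersection with $B$, which is a product of diagonal subgroups. So every chain of such subgroups has length at most $a\leq c$. Apply Lemma \ref{tw_escape} in $K$, with the epimorphism $K\cap G_1\to R_h$. Until $R_h$ is reached, any $L^5$ further entries enlarge the current subgroup, except with probability $2^{-L^5}$. The claim follows.

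\begin{step}
We complete the induction.
\end{step}
Return to the original system. By Lemma \ref{tw_escape} with $M=R_{j'}$, the probability that $A_{j'}$ is transitive and $R_{j'}=R_h\neq S$ is at most $2^{-(h-j')}\leq2^{-L^3}$. Altogether, $R_h\neq S$ with probability at most $c\epsilon_{i-1}+(2c+4)2^{-L^3}\leq\epsilon_i$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec_main}

We use a theorem of Pyber (see \cite{Lub}): there is an absolute constant $b$ such that every finite group has at most $j^b$ core-free maximal subgroups of index $j$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\lambda$ be an integer larger than a suitable absolute constant. We show by induction on $|G|$ that there is a single class of generating $k$-tuples whenever
\[
\log\nu(G)\leq2^\lambda,\qquad k>d(G),\qquad k\geq\lambda^{73}.
\]
This suffices, since $\log\log\nu(G)\geq2$ for non-soluble $G$.

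Let $N$ be a minimal normal subgroup of $G$. By Proposition \ref{abelian}, we may assume that $N=S_1\times\dots\times S_n$ is non-abelian. Fix generators $g_1,\dots,g_{k-1}$ of $G$, and let $\Omega=g_1N\times\dots\times g_{k-1}N$. By induction, every generating tuple is equivalent to some $x\in\Omega\times N$, and as before we may assume $x_k\neq1$. It is enough to prove that $x$ is equivalent to $(y,1)$ for more than half of the $y\in\Omega$. Put $T=\lambda^{72}$ and $t=T+\lambda$, so that $k-1-t\geq t$.

\setcounter{step}{0}
\begin{step}
We reduce to the case $N\leq\gen{x_1,\dots,x_t,x_k}$.
\end{step}
Let $Y=\gen{x_k}$ and $G_1=S_1\times C_G(S_1)$, and let $\pi\colon G_1\to S_1$ be the projection. By (F1), $|G:G_1|\leq n|\Out(S_1)|\leq2^{2\lambda}$. Theorem \ref{simple} and Lemma \ref{trans} provide a tuple in the $Y$-class of $(x_1,\dots,x_{k-1})$ for which $A_T$ is transitive and $R_T=S_1$.

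For $j\geq T$, let $D_j=A_j\cap N$. This subgroup contains $x_k\neq1$ and is normalized by $A_j$, which permutes the factors of $N$ transitively. So $\pi(D_j)$ is a non-trivial normal subgroup of $R_j=S_1$, and $D_j$ is subdirect in $N$. It is therefore a product of diagonal subgroups, over a partition of the factors into blocks of equal size.

If $D_j\neq N$, then $N_G(D_j)\neq G$. By Lemma \ref{escape}, we can arrange that $x_{j+1}\notin N_G(D_j)$ without changing the first $j$ entries. Then $D_{j+1}>D_j$, and the size of the blocks is at least halved. Since $n\leq2^\lambda$, we reach a tuple with $D_t=N$.

As $Y\leq N$, the moves that we have used agree modulo $N$ with an element of $\Aut(F_{k-1})$. This element maps $\Omega$ bijectively onto the product of the cosets of the new entries, and it preserves the class of each $(y,1)$. So we may replace $x$ by the new tuple and $\Omega$ by $x_1N\times\dots\times x_{k-1}N$.

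\medskip
Choose $y\in\Omega$ uniformly, and for $0\leq i\leq t$ put
\[
y^{(i)}=(y_1,\dots,y_i,x_{i+1},\dots,x_t,y_{t+1},\dots,y_{k-1}).
\]
\begin{step}
With probability greater than $1/2$, all the tuples $y^{(i)}$ generate $G$.
\end{step}
Each of them generates $G$ modulo $N$. If one fails to generate $G$, then $y_{t+1},\dots,y_{k-1}$ lie in a maximal supplement $M$ of $N$. For a given $M$, this has probability at most $|G:M|^{-t}$.

Let $C=C_G(N)$ and let $R$ be the core of $M$. Then $R\leq C$, and since $G/R$ is primitive, $C/R$ is either trivial or a non-abelian chief factor. The quotient of $C$ by the intersection of the cores of the second kind is the direct product of the groups $C/R$. Hence there are at most $1+\log\nu(G)\leq2^{\lambda+1}$ possible cores. By Pyber's theorem, the probability of failure is at most $2^{\lambda+1}\sum_{j\geq2}j^{b-t}<1/2$.

\begin{step}
If all the $y^{(i)}$ generate $G$, then $x$ is equivalent to $(y,1)$.
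\end{step}
By Step 1, the entries $x_{t+1},\dots,x_{k-1}$ can be multiplied by arbitrary elements of $N$. So $x$ is equivalent to $(y^{(0)},x_k)$, and hence to $(y^{(0)},1)$. Two consecutive tuples $y^{(i-1)}$ and $y^{(i)}$ differ in at most one entry. Up to order they are $(z,u)$ and $(z,u')$, and since both generate $G$, the tuples
\[
(z,u,1),\qquad(z,u,u'),\qquad(z,1,u'),\qquad(z,u',1)
\]
are equivalent. Thus $x$ is equivalent to $(y^{(t)},1)=(y,1)$.
\end{proof}

\end{document}
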